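# Sphere theorems beyond 4½-positivity of the curvature operator of the second kind

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed orientable six-manifold with $4\frac23$-positive curvature operator of the second kind is diffeomorphic to $S^6$. This hypothesis allows negative isotropic curvature. The proof uses a new criterion for the vanishing of $\pi_2$, obtained from pseudoholomorphic curves in $T^*SO(n)$. We also prove the rational homology version of X. Li's conjecture in every dimension, with the sharp constant $n+\frac{n-2}{n}$.

## 1. Introduction

Manifolds are connected, and $K_{ij}=R_{ijij}$ is positive on the round sphere. The curvature operator of the second kind is the form
$$\mathring R(S,S')=\sum R_{iklj}S_{ij}S'_{kl}$$
on the space $S^2_0$ of traceless symmetric two-tensors. If its eigenvalues are $\lambda_1\le\lambda_2\le\cdots$, it is called *$\alpha$-positive* when
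$$\lambda_1+\dots+\lambda_{\lfloor\alpha\rfloor}+(\alpha-\lfloor\alpha\rfloor)\lambda_{\lfloor\alpha\rfloor+1}>0 .$$
The condition weakens as $\alpha$ grows. Put $\alpha_n=n+\frac{n-2}{n}$.

### Known results

Improving on Cao–Gursky–Tran [CGT], Li [L1] proved that $4\frac12$-positivity implies positive isotropic curvature (PIC), and that $\alpha_n$-positivity implies $\operatorname{Ric}>0$. By Micallef–Moore [MM], the universal cover of a closed $4\frac12$-positive manifold of dimension $n\ge4$ is therefore homeomorphic to $S^n$. The PIC classification, completed by Brendle–Tsiamis [BT] (see also Chow–Wang [CW] for $n=5,6$), upgrades this to a diffeomorphism. Cheng–Wang [ChW] showed that $\frac{10}3$ is the optimal constant for deducing PIC1.

Li conjectured that a closed $\alpha_n$-positive manifold is diffeomorphic to a spherical space form. To my knowledge, the constant $4\frac12$ in the sphere theorem has not been improved in any dimension.

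For rational homology, Nienhaus–Petersen–Wink [NPW] proved that a closed $\frac{n+2}2$-nonnegative manifold is flat or a rational homology sphere. Their bounds for individual Betti numbers $b_p$ reach $\alpha_n$ for $5\le p\le n/2$, but they grow only like $\frac34n$ for $p=2$ and $\frac9{10}n$ for $p=3$. Li [L2] and Li–Petersen [LP] proved homology sphere theorems under $\frac{n+2}2$-positivity of shifted versions of $\mathring R$.

### New results

**Theorem A.** *Let $M^6$ be closed, with $\lambda_1+\lambda_2+\lambda_3+\lambda_4+\frac23\lambda_5>0$ at every point. If $M$ is orientable, it is diffeomorphic to $S^6$. Otherwise its orientable double cover is.*

**Theorem B.** *Let $M^n$ be closed, $n\ge5$.*

1. *If $\mathring R$ is $\alpha_n$-positive, then $b_p(M)=0$ for $1\le p\le n-1$.*
2. *If $\mathring R$ is $(2n-4)$-positive, then $b_2(M)=0$.*
3. *If $1\le p\le n/2$ and $\mathring R$ is $\frac{3pn}{2(p+1)}$-positive, then $b_p(M)=0$.*

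Part 1 is sharp, because $S^{n-1}\times S^1$ is $\alpha$-positive for every $\alpha>\alpha_n$. Part 2 is optimal up to an additive error of 4, because the product of unit spheres $S^2\times S^{n-2}$ is $\alpha$-positive for $\alpha>2n-\frac8n$. Both spectra are listed in [L2, §2].

Identify $\Lambda^2\mathbb R^n$ with $\mathfrak g=\mathfrak{so}(n)$, with inner product $\langle\xi,\eta\rangle=\frac12\operatorname{tr}\xi^T\eta$. For $\xi=\sum\xi_a\,e_{2a-1}\wedge e_{2a}$ in normal form, set $\|\xi\|_1=\sum|\xi_a|$. The dual norm is the operator norm $\max|\xi_a|$. Theorem A rests on the following criterion.

**Theorem C.** *Let $M^n$ be closed, $n\geq3$. Suppose that for all orthonormal pairs $e_1,e_2$,*
$$\operatorname{Ric}(e_1,e_1)+\operatorname{Ric}(e_2,e_2)>\frac{n+6}{4}\,\|R(e_1\wedge e_2)\|_1. \tag{1}$$
*Then $\pi_2(M)=0$.*

Li's conjecture itself remains open. For the diffeomorphism conclusion I improve the constant only in dimension six, and I do not identify the deck involution in the nonorientable case.

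### The hypotheses are not covered by earlier ones

*Theorem A.* Let $I$ have constant curvature one, and let $I+W$ be the suitably scaled curvature tensor of $\mathbb{CP}^2$ on $\mathbb R^4$. On $\mathbb R^6$, add to $I+tW$ a large multiple of the Kulkarni–Nomizu product of $g$ with $e_5^2+e_6^2$. The nine lowest eigenvalues of $\mathring R$ are $1-2t$ (three times) and $1+t$ (six times). One isotropic curvature equals $4(1-t)$. For $1<t<\frac{14}{13}$ this tensor is $4\frac23$-positive and has a negative isotropic curvature.

*Theorem B.* Take the diagonal curvature tensor with $K_{1j}=1-\frac n{20}$ for $2\le j\le17$ and all other $K_{ij}=1$. Then $\mathring R\ge \mathrm{Id}-B$, where $B\ge0$ and $\operatorname{tr}B\le(16+4)\frac n{20}<\alpha_n$. So $\mathring R$ is $\alpha_n$-positive. Tracing the shifted operator of [LP] over the first $\frac{n+2}2$ of the tensors $E_{1j}$ defined below gives $-\frac n{10}+O(1)$. Hence, for large $n$, the hypothesis of [LP] fails. The same test tensors show that the hypothesis of [L2] fails.

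## 2. Algebraic preliminaries

We use the standard weight principle ([NPW]; see also [LP, §2]).

**Lemma 1.** *Let $\mathring R$ be $\alpha$-positive. If $T\ge0$ is a nonzero operator on $S_0^2$ with $\operatorname{tr}T\ge\alpha\|T\|$, then $\operatorname{tr}(T\mathring R)>0$.*

*Proof.* In an eigenbasis of $\mathring R$, the diagonal entries $w_i$ of $\alpha T/\operatorname{tr}T$ lie in $[0,1]$ and sum to $\alpha$. Under these constraints, the minimum of $\sum w_i\lambda_i$ is the sum defining $\alpha$-positivity. ∎

Write $\mathring R[S]=\mathring R(S,S)$. A sum $\sum w_k\mathring R[S_k]$ equals $\operatorname{tr}(T\mathring R)$ for $T=\sum w_kS_k\otimes S_k$. Its value on the unit sphere is $\operatorname{tr}T$.

For $i\neq j$ define the unit tensors
$$E_{ij}=\frac{e_i\otimes e_j+e_j\otimes e_i}{\sqrt2},\qquad D_{ij}=\frac{e_i\otimes e_i-e_j\otimes e_j}{\sqrt2}.$$
For traceless $D=\operatorname{diag}(d_i)$ and $D'=\operatorname{diag}(d_i')$, the definition gives
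$$\begin{gathered}\mathring R(E_{ij},E_{kl})=R_{iklj}+R_{ilkj},\qquad \mathring R(D,D')=-\sum_{i\ne j}d_id'_jK_{ij},\\ \mathring R(D,E_{kl})=-\sqrt2\sum_i d_iR_{ikil}.\end{gathered}\tag{2}$$
In particular $\mathring R[E_{ij}]=\mathring R[D_{ij}]=K_{ij}$.

Write $K_{12|34}=K_{13}+K_{14}+K_{23}+K_{24}$, and similarly for other pairs. As in [CGT, L1], attach to an orthonormal four-frame the orthonormal tensors
$$u=\tfrac{E_{13}+E_{24}}{\sqrt2},\quad u'=\tfrac{E_{14}-E_{23}}{\sqrt2},\quad v=\tfrac{E_{13}-E_{24}}{\sqrt2},\quad v'=\tfrac{E_{14}+E_{23}}{\sqrt2},$$
and $\psi=\frac12\operatorname{diag}(1,1,-1,-1,0,\dots,0)$. By (2) and the Bianchi identity,
$$\mathring R[u]+\mathring R[u']=\tfrac12K_{12|34}-3R_{1234},\qquad \mathring R[v]+\mathring R[v']=\tfrac12K_{12|34}+3R_{1234},\tag{3}$$
$$K_{12|34}=2\mathring R[\psi]+K_{12}+K_{34},\tag{4}$$
$$\mathring R[v]-\mathring R[v']=\mathring R(E_{12},E_{34})-\mathring R(D_{12},D_{34}).\tag{5}$$

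## 3. Proof of Theorem B

Let $\mathcal W(\omega)$ be the curvature term in the Bochner formula for a unit $p$-form $\omega$. On the unit sphere it equals $p(n-p)$. If $\mathcal W$ is everywhere positive, then $b_p=0$.

**Part 3.** Put $\theta=p/n\le\frac12$ and $\gamma_{ij}=\langle\iota_{e_i}\omega,\iota_{e_j}\omega\rangle$. Then $0\le\gamma\le g$ and $\operatorname{tr}\gamma=p$. Choose a basis in which $\gamma=\operatorname{diag}(\gamma_i)$.

Let $S\in S_0^2$ act on forms as a derivation, so that $\langle S\omega,\omega\rangle=\langle S,\gamma\rangle$. The eigenvalues of this action are sums of $p$ eigenvalues of $S$. Since $S$ is traceless, Cauchy–Schwarz gives
$$|S\omega|^2\le p(1-\theta)|S|^2 .$$

For an orthonormal eigenbasis $S_a$ of $\mathring R$, the identity [NPW, Proposition 2.1] reads
$$\tfrac32\mathcal W(\omega)=\sum_a\lambda_a|S_a\omega|^2+(1-2\theta)\langle\operatorname{Ric},\gamma\rangle+\theta^2\operatorname{scal}.$$
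By (2) we also have
$$\sum_a\lambda_a\langle S_a\omega,\omega\rangle^2=\mathring R[\gamma-\theta g]=-2\sum_{i<j}(\gamma_i-\theta)(\gamma_j-\theta)K_{ij}.$$
Take $t=\frac{1-2\theta}{2(1-\theta)}\in[0,\frac12]$. Combining the two identities gives
$$\tfrac32\mathcal W(\omega)=\sum_a\lambda_a\big(|S_a\omega|^2-t\langle S_a\omega,\omega\rangle^2\big)+\sum_{i<j}w_{ij}\mathring R[E_{ij}],$$
where
$$w_{ij}=(1-2\theta)(\gamma_i+\gamma_j)+2\theta^2-2t(\gamma_i-\theta)(\gamma_j-\theta).$$

The weight $w_{ij}$ is affine in each of $\gamma_i,\gamma_j\in[0,1]$. It equals $\theta^2/(1-\theta)$ at the corner $(0,0)$ and $1-\theta$ at the other three corners. Hence $0\le w_{ij}\le1-\theta$.

Thus $\frac32\mathcal W(\omega)=\operatorname{tr}(T\mathring R)$ with
$$T\ge0,\qquad \|T\|\le(p+1)(1-\theta),\qquad \operatorname{tr}T=\tfrac32pn(1-\theta).$$
Lemma 1 proves part 3.

**Part 2.** Write $\omega=\sum\sigma_a\,e_{2a-1}\wedge e_{2a}$ with $\sigma_1\ge\sigma_2\ge\dots\ge0$ and $\sum\sigma_a^2=1$. Let $U_{ab}$ and $V_{ab}$ be the two quantities in (3) for the frame $e_{2a-1},e_{2a},e_{2b-1},e_{2b}$. Since $\mathcal W(\omega)=\langle\operatorname{Ric},\gamma\rangle-2R(\omega,\omega)$,
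$$\mathcal W(\omega)=\sum_{a<b}\big(w^+_{ab}U_{ab}+w^-_{ab}V_{ab}\big)+\sum_a\sigma_a^2(K_{2a-1,n}+K_{2a,n}),$$
where $w^\pm_{ab}=\sigma_a^2+\sigma_b^2\pm\frac23\sigma_a\sigma_b$. The last sum is present only for odd $n$.

Put $r_{ab}=\max(w^+_{ab}-1,0)$. We claim that $\sum_{a<b} r_{ab}\le\frac13$. If $r_{ab}>0$, then $\sigma_a^2+\sigma_b^2>\frac34$, which forces $a=1$. If there are $k\geq1$ such pairs and $x=1-\sigma_1^2$, then
$$\sum r_{ab}\le-(k-1)x+\tfrac23\sqrt{kx(1-x)}.$$
This is at most $\frac13$ for $k=1$, and at most $\frac{k}{9(k-1)}\le\frac29$ for $k\ge2$. The claim follows.

Now use (4) to rewrite the portion $r_{ab}(U_{ab}+V_{ab})$ of each summand. The remaining weights $w^\pm_{ab}-r_{ab}$ and $\sigma_a^2$ lie in $[0,1]$, and they are attached to orthonormal tensors. The new terms involve only diagonal tensors and the $E_{2a-1,2a}$. These two families are orthogonal to each other and to the previous tensors, and each has total weight $2\sum r_{ab}\le\frac23$.

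So $\mathcal W(\omega)=\operatorname{tr}(T\mathring R)$ with $0\le T\le\mathrm{Id}$ and $\operatorname{tr}T=2(n-2)$. Lemma 1 proves part 2.

**Part 1.** We may pass to the orientable cover and assume $p\le n/2$. For $p=1$, use $\operatorname{Ric}>0$ [L1, Theorem 1.6]. For $p=2$, use $2n-4>\alpha_n$. For $p\ge3$, use
$$\frac{3pn}{2(p+1)}-\alpha_n\ge\frac{9n}8-\alpha_n=\frac{(n-4)^2}{8n}>0.\qquad∎$$

## 4. Proof of Theorem C

Micallef and Moore test the second variation of a minimal sphere on holomorphic sections. We test it on an entire orthonormal frame multiplied by a single function. The frame and the function come from a nonlinear Cauchy–Riemann system.

### 4.1 The system

Fix an integer $q\ge2$ and a number $\delta>0$, and put $\kappa=n^{-1/(2q)}$. For $y\in\mathfrak g$ with normal form coefficients $y_a$, define
$$H(y)=\big(1+\tfrac12\operatorname{tr}\,[(y^Ty)^q]\big)^{1/(2q)}=\Big(1+\sum y_a^{2q}\Big)^{1/(2q)},\qquad N=\operatorname{grad}H .$$
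The function $H$ is smooth and Ad-invariant, and $N$ has coefficients $(y_a/H)^{2q-1}$. Using Hölder's inequality for the second assertion, we have
$$H\ge\max(1,\|y\|_{\rm op}),\qquad\|\kappa N\|_1\le1,\qquad\langle y,N\rangle=H-H^{1-2q}.\tag{6}$$
Define a positive definite operator $G=G(y)$ on $\mathfrak g$ by
$$Gb=H^{-1}\big(\kappa\langle N,b\rangle N+\delta b\big).$$

Let $\nabla_j=\partial_j+\Gamma_j$, $j=1,2$, be a smooth metric connection on the trivial $\mathbb R^n$-bundle over $\mathbb C$, with curvature $\Omega=[\nabla_1,\nabla_2]$. Let $\mathbb D$ be a closed disc centred at $0$. For $(U,y):\mathbb D\to SO(n)\times\mathfrak g$ put
$$A_j=(\partial_jU+\Gamma_jU)U^{-1},\qquad B_j=\partial_jy+[\Gamma_j,y]-\tfrac12[A_j,y].$$

**Proposition 2.** *There is a smooth solution of*
$$A_1=-GB_2,\qquad A_2=GB_1,\qquad y|_{\partial\mathbb D}=0,\qquad U(0)=\mathrm{Id}.\tag{7}$$
*With $h=\sqrt{H(y)}$ and $\mathcal E=4\kappa|dh|^2+\delta|B|^2/H$, it satisfies*
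$$\int_{\mathbb D}\mathcal E=-\int_{\mathbb D}\langle y,\Omega\rangle\le\int_{\mathbb D} h^2\|\Omega\|_1.\tag{8}$$

*Proof.* We follow Gromov's scheme [G] of compactness followed by a mod 2 degree argument. Consider (7) for all the connections $\partial+t\Gamma$, $0\le t\le1$. Constants in this proof may depend on $n,\mathbb D,\Gamma,q,\delta$, but not on $t$ or on the solution.

*Step 1: ellipticity.* Trivialize the tangent bundle of $X=SO(n)\times\mathfrak g$ by
$$a=dU\,U^{-1},\qquad b=dy-\tfrac12[a,y].$$
Then $J(a,b)=(Gb,-G^{-1}a)$ is an almost complex structure on $X$. For $\mathbf u=(U,y)$, the differential equations in (7) have the form
$$\partial_2\mathbf u=J\partial_1\mathbf u+t\,\nu(z,\mathbf u)$$
with $\nu$ smooth.

The distribution $\{b=0\}$ is totally real on all of $X$, and along $L=\{y=0\}$ it equals $TL$. So the boundary condition is totally real and has Maslov index zero.

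The graph of a solution is a pseudoholomorphic curve in $\mathbb C\times X$ with boundary on the totally real submanifold $\partial\mathbb D\times L$. The following standard facts therefore apply [MS, Theorems B.4.1, B.4.2, C.1.10]:

- Solutions of class $W^{1,4}$ are smooth up to the boundary.
- Uniform local $C^1$ bounds give smooth subsequential convergence.
- The linearized boundary problem is Fredholm of index $\dim\mathfrak g$. The condition $U(0)=\mathrm{Id}$ lowers the index to zero.

*Step 2: the energy identity.* We have $\nabla_1A_2-\nabla_2A_1=\Omega+[A_1,A_2]$. By Ad-invariance of the inner product,
$$\partial_1\langle y,A_2\rangle-\partial_2\langle y,A_1\rangle=\langle B_1,A_2\rangle-\langle B_2,A_1\rangle+\langle y,\Omega\rangle .$$
Ad-invariance also gives $\partial_jH=\langle N,B_j\rangle$ and $\partial_j|y|^2=2\langle y,B_j\rangle$. In particular $\sum_j\langle B_j,GB_j\rangle=\mathcal E$. For a solution of (7), it follows that
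$$\partial_1\langle y,A_2\rangle-\partial_2\langle y,A_1\rangle=\mathcal E+\langle y,\Omega\rangle .\tag{9}$$
Integrating, and using $y|_{\partial\mathbb D}=0$ and (6), proves (8).

*Step 3: a bound for $y$.* Define $w>0$ by
$$w^2=\kappa\Big(H^2+\frac{H^{2-2q}}{q-1}\Big)+\delta|y|^2 .$$
The ratio $w/H$ lies between two positive constants. By (6),
$$\langle y,GB_j\rangle=\frac{w\,\partial_jw}{H},\qquad\langle y,Gy\rangle\le\frac{w^2}{H}.$$
Cauchy–Schwarz for $G$ now gives $\mathcal E\ge|dw|^2/H$. The left side of (9) equals
$$\operatorname{div}\frac{w\nabla w}{H}=w\operatorname{div}\frac{\nabla w}{H}+\frac{|dw|^2}{H}.$$
Therefore
$$\operatorname{div}\Big(\frac wH\,\nabla\log w\Big)\ge\frac{\langle y,\Omega\rangle}{w}\ge-C .$$
On $\partial\mathbb D$, $w$ is a fixed constant. The maximum principle for uniformly elliptic divergence form operators with bounded coefficients [GT, Theorem 8.16] bounds $\log w$ from above. So $|y|\le C$. Then (7) and (8) give $\int|d\mathbf u|^2\le C$.

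*Step 4: a gradient bound.* Suppose that $\sup|d\mathbf u_k|\to\infty$ along a sequence of solutions. Rescale at points of maximal gradient, using conformal boundary charts where needed. The rescaled connection coefficients tend to zero.

By Steps 1 and 3, a subsequence converges to a nonconstant $J$-holomorphic map with bounded image and finite energy. It is defined on the plane, or on a half-plane with $y=0$ on the boundary. It satisfies (9) with $\Omega=0$.

Take a cutoff $\chi\geq0$ equal to $1$ on $\{|z|\le r\}$, supported in $\{|z|\le2r\}$, with $|d\chi|\le2/r$. Then
$$\int\chi\,\mathcal E\le C\int|d\chi||A|\le C\Big(\int_{|z|\ge r}|A|^2\Big)^{1/2}\longrightarrow0\qquad(r\to\infty).$$
So $\mathcal E=0$ and the limit is constant, a contradiction. Hence the set $Z$ of all solutions $(t,\mathbf u)$ is compact.

*Step 5: degree.* Let $\mathcal B$ be the Banach manifold of $W^{1,4}$ maps satisfying the last two conditions in (7). Define the smooth map
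$$\mathcal F:[0,1]\times\mathcal B\to L^4(\mathbb D,\mathfrak g^2),\qquad \mathcal F=(A_1+GB_2,\ A_2-GB_1).$$
Its zero set is $Z$. Since Fredholm maps are locally proper, $Z$ has a closed neighbourhood $\mathcal N$ on which $\mathcal F$ is proper and Fredholm of index one.

At $t=0$, (8) shows that the only solution is $(\mathrm{Id},0)$. The linearized equation there says that $\delta b+ia$ is holomorphic, with $b|_{\partial\mathbb D}=0$ and $a(0)=0$. So the linearization is injective. It has index zero, so it is invertible.

Suppose there is no solution at $t=1$. By the Sard–Smale theorem [S], $\mathcal F$ has regular values on the interior of $\mathcal N$ arbitrarily close to $0$. For a sufficiently small one, the preimage in $\mathcal N$ avoids the frontier of $\mathcal N$ and the slice $t=1$. It meets the slice $t=0$ exactly once, transversally. It is thus a compact one-manifold with exactly one boundary point, which is impossible. ∎

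### 4.2 The second variation

Write $\rho=\operatorname{Ric}(e_1,e_1)+\operatorname{Ric}(e_2,e_2)$. By (1) and compactness, there are constants $\beta>\frac{n+6}4$ and $\varepsilon,C_0>0$ such that
$$\beta\|R(e_1\wedge e_2)\|_1+2\varepsilon\le\rho\le C_0\tag{10}$$
for all orthonormal pairs.

Suppose $\pi_2(M)\ne0$. By Sacks–Uhlenbeck [SU, Theorem 5.9], there is a nonconstant conformal branched immersion $f:S^2\to M$ of least area in its homotopy class. On $\mathbb C\subset S^2$, away from the branch points, write $\partial_jf=\sqrt\mu\,e_j$ with $e_1,e_2$ orthonormal. Let $\pi$ be the normal projection. Integrals below are taken with respect to Lebesgue measure.

The second variation formula for area, for a not necessarily normal field $W$, gives
$$\begin{aligned}0\le\int\Big(&|\pi\nabla W|^2+2\langle\nabla_1W,e_1\rangle\langle\nabla_2W,e_2\rangle-2\langle\nabla_1W,e_2\rangle\langle\nabla_2W,e_1\rangle\\&-\mu\sum_{j=1}^2R(W,e_j,W,e_j)\Big).\end{aligned}\tag{11}$$
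This holds first for smooth $W$ with compact support away from the finitely many branch points. The coefficients are bounded and points have zero capacity, so it extends to all compactly supported Lipschitz $W$.

Trivialize $f^*TM$ orthonormally over $\mathbb C$. Its curvature satisfies $\|\Omega\|_1=\mu\|R(e_1\wedge e_2)\|_1$. Apply Proposition 2 on $\mathbb D=\{|z|\le r^2\}$, where $r$ is large. The parameters $q,\delta$ will be chosen independently of $r$.

Let $\varphi=1$ on $|z|\le r$, and $\varphi=2-\log|z|/\log r$ on $r\le|z|\le r^2$. Put
$$\tilde h=h-1+\varphi .$$
Then $0\le\tilde h\le h$, and $\tilde h=0$ on $\partial\mathbb D$.

Insert the $n$ columns of $\tilde hU$, extended by zero, into (11) and add. With $M_j=(\partial_j\tilde h)\mathrm{Id}+\tilde hA_j$, we obtain
$$\int_{\mathbb D}\tilde h^2\rho\,\mu\le\int_{\mathbb D}Q(M_1,M_2),\tag{12}$$
where, in terms of the Frobenius norm,
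$$Q(M_1,M_2)=|\pi M_1|_F^2+|\pi M_2|_F^2+2\langle e_1,M_1M_2^Te_2\rangle-2\langle e_2,M_1M_2^Te_1\rangle .$$

Let $\xi=\kappa(\tilde h/h)N$. By (6), $\|\xi\|_1\le1$. By (7), $M_j=M_j'+M_j''$, where
$$M_1'=\partial_1h\,\mathrm{Id}-2\,\partial_2h\,\xi,\qquad M_2'=\partial_2h\,\mathrm{Id}+2\,\partial_1h\,\xi,$$
$$|M''|_F^2\le C(n)\big(|d\varphi|^2+\delta^2|B|^2/H\big).$$
We have $\operatorname{tr}(\pi\xi)=0$, and the skew part of $M_1'M_2'^{\,T}$ is $-2|dh|^2\xi$. Hence
$$Q(M_1',M_2')=\big(n-2+4|\pi\xi|_F^2+8\langle\xi e_1,e_2\rangle\big)|dh|^2 .$$

The coefficient is convex in $\xi$. The ball $\|\xi\|_1\le1$ is the convex hull of the unit simple two-forms. For such a form,
$$|\pi\xi|_F^2=2-|\xi e_1|^2-|\xi e_2|^2,\qquad\langle\xi e_1,e_2\rangle\le|\xi e_1||\xi e_2| .$$
Therefore
$$Q(M_1',M_2')\le(n+6)|dh|^2 .$$

The quadratic form $Q$ has bounded coefficients, and $|M'|_F\le C(n)|dh|$. So for each $\eta>0$ there is a constant $C_1=C_1(n,\eta)$ with
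$$Q(M_1,M_2)\le(n+6+\eta)|dh|^2+C_1\big(|d\varphi|^2+\delta^2|B|^2/H\big).$$
Choose $\eta$ small and $q$ large so that $n+6+\eta\le4\beta\kappa$. Then choose $\delta\le\beta/C_1$. With these choices, $Q\le\beta\mathcal E+C_1|d\varphi|^2$.

Combining (12), (8) and (10) gives
$$\int_{\mathbb D}\tilde h^2\rho\,\mu\le\int_{\mathbb D} h^2(\rho-2\varepsilon)\mu+C_1\int_{\mathbb D}|d\varphi|^2 .$$
Moreover,
$$(h^2-\tilde h^2)\rho\le2C_0h(1-\varphi)\le\varepsilon h^2+\frac{C_0^2}{\varepsilon}(1-\varphi)^2 .$$
Since $h\ge1$, we conclude that
$$\varepsilon\int_{\mathbb D}\mu\le\frac{C_0^2}{\varepsilon}\int_{|z|\ge r}\mu+\frac{2\pi C_1}{\log r}.$$
As $r\to\infty$, the left side tends to $\varepsilon\operatorname{Area}(f)>0$ and the right side tends to zero. This contradiction proves Theorem C. ∎

## 5. Proof of Theorem A

**Proposition 3.** *In dimension six, $\frac{14}3$-positivity of $\mathring R$ implies (1).*

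*Proof.* Let $f_1,f_2$ be orthonormal. By the normal form of two-forms, there is an orthogonal complex structure whose Kähler form $\omega$ satisfies
$$\|R(f_1\wedge f_2)\|_1=R(f_1\wedge f_2,\omega).$$
Decompose the isotropic vector $f_1+if_2$ into its two types with respect to this complex structure. This gives an orthonormal basis with
$$\omega=e_1\wedge e_2+e_3\wedge e_4+e_5\wedge e_6,\qquad f_1=ce_1+se_3,\qquad f_2=ce_2-se_4,$$
where $c^2+s^2=1$. We must prove that
$$\Phi=\operatorname{Ric}(f_1,f_1)+\operatorname{Ric}(f_2,f_2)-3R(f_1\wedge f_2,\omega)>0 .$$

Let $u,u',v,v',\psi$ be the tensors of Section 2 for the frame $e_1,\dots,e_4$. Let $\eta_1,\eta_2$ be the tensors $u,u'$ for the frame $f_1,f_2,e_5,e_6$. Define
$$\phi=\tfrac14\operatorname{diag}(2,2,-1,-1,-1,-1),\qquad\zeta=c\phi+sv,$$
$$\xi_1=cu+\tfrac{s}{2\sqrt2}(D_{12}+4D_{34}),\qquad\xi_2=cu'+\tfrac{s}{2\sqrt2}(-E_{12}+4E_{34}).$$
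We claim that
$$\begin{aligned}\Phi={}&2\mathring R[\zeta]+\mathring R[\xi_1]+\mathring R[\xi_2]+\mathring R[\eta_1]+\mathring R[\eta_2]+\frac{c^2}4\sum_{3\le i<j}K_{ij}\\&+s^2\Big(\tfrac12\mathring R[\psi]+\tfrac58\mathring R[E_{34}]+\tfrac58\mathring R[D_{34}]+\tfrac14K_{12|34}+\tfrac12K_{34|56}\Big).\end{aligned}\tag{13}$$

To verify this, put $m_a=\sum_{i\in\{2a-1,2a\}}(R_{i1i3}-R_{i2i4})$ for $a=1,2,3$. Expanding $\Phi$ and using (3),
$$\begin{aligned}\Phi-\mathring R[\eta_1]-\mathring R[\eta_2]={}&c^2\big(-K_{12}+K_{12|34}+\tfrac12K_{12|56}-3R_{1234}\big)\\&+s^2\big(5K_{34}+K_{12|34}+\tfrac12K_{34|56}+3R_{1234}\big)\\&+cs(-m_1+5m_2+m_3).\end{aligned}\tag{14}$$
By (2),
$$\begin{aligned}2\mathring R[\zeta]={}&c^2\Big(-K_{12}+\tfrac12K_{12|34}+\tfrac12K_{12|56}-\tfrac14\sum_{3\le i<j}K_{ij}\Big)\\&+cs(-2m_1+m_2+m_3)+2s^2\mathring R[v].\end{aligned}\tag{15}$$
Formula (2) also gives
$$\mathring R(D_{12},u)=-\mathring R(E_{12},u')=\frac{m_1}{\sqrt2},\qquad\mathring R(D_{34},u)=\mathring R(E_{34},u')=\frac{m_2}{\sqrt2}.$$
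Together with (3) and (5), this yields
$$\begin{aligned}\mathring R[\xi_1]+\mathring R[\xi_2]={}&c^2\big(\tfrac12K_{12|34}-3R_{1234}\big)+cs(m_1+4m_2)\\&+s^2\big(\tfrac14K_{12}+4K_{34}-\mathring R[v]+\mathring R[v']\big).\end{aligned}\tag{16}$$
Subtract (15) and (16) from (14), and use (3). What remains is
$$\frac{c^2}4\sum_{3\le i<j}K_{ij}+s^2\big(K_{34}-\tfrac14K_{12}+\tfrac12K_{12|34}+\tfrac12K_{34|56}\big).$$
By (4), this proves (13).

Read each $K_{ij}$ in (13) as $\mathring R[E_{ij}]$. Then $\Phi=\operatorname{tr}\big((T_1+T_2)\mathring R\big)$, where $T_1,T_2\ge0$ correspond to the two lines of (13).

The tensors $\zeta,\xi_1,\xi_2,\eta_1,\eta_2$ are mutually orthogonal, and $\zeta\perp E_{ij}$ for $3\le i<j$. Their norms are given by
$$2|\zeta|^2=\tfrac32c^2+2s^2,\qquad|\xi_a|^2=c^2+\tfrac{17}8s^2,\qquad|\eta_a|^2=1 .$$
Hence
$$\|T_1\|\le\max\big(\tfrac32c^2+2s^2,\ \tfrac54c^2+\tfrac{17}8s^2\big)\le\tfrac32c^2+\tfrac{17}8s^2 .$$
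The tensors in the second line of (13) are orthonormal, so $\|T_2\|\le\frac58s^2$.

Evaluating $\Phi$ on the unit sphere gives $\operatorname{tr}(T_1+T_2)=10-3(c^2-s^2)=7c^2+13s^2$. Therefore
$$\tfrac{14}3\|T_1+T_2\|\le7c^2+\tfrac{77}6s^2\le\operatorname{tr}(T_1+T_2).$$
Lemma 1 gives $\Phi>0$. ∎

*Proof of Theorem A.* Since $\frac{14}3<\alpha_6$, we have $\operatorname{Ric}>0$. So the universal cover $\widetilde M$ is closed.

Proposition 3 and Theorem C give $\pi_2(\widetilde M)=0$. By the Hurewicz theorem and Poincaré duality, the integral homology groups $H_1,H_2,H_4,H_5$ of $\widetilde M$ vanish and $H_3$ is free. Theorem B gives $b_3(\widetilde M)=0$. So $\widetilde M$ is a homotopy six-sphere, and it is diffeomorphic to $S^6$ by the h-cobordism theorem and [KM].

Finally, $|\pi_1(M)|\,\chi(M)=\chi(S^6)=2$. By Theorem B, $\chi(M)=2$ if $M$ is orientable and $\chi(M)=1$ otherwise. Thus $\widetilde M$ is $M$ in the first case and its orientable double cover in the second. ∎
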